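\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\bA}{\mathbb A}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\zz}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fz}{\mathfrak z}
\newcommand{\m}{\mathbf m}

\title{Truncated Rankin--Selberg periods and both directions of the split global non-tempered Gan--Gross--Prasad conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We integrate automorphic forms on $\GL_n\times\GL_{n+1}$ over large compact subsets of the adelic quotient of $\GL_n$, and study the polynomial part of the asymptotic expansion. On a representation of Arthur type, it is zero unless the parameter is relevant. In the relevant case its coefficient in the expected degree is an Euler product, proportional to the residue constructed by Boisseau. This proves both directions of the global non-tempered Gan--Gross--Prasad conjecture, for a regularization that does not presuppose relevance. The result extends to all isobaric representations, and produces derivatives of $L$-functions when central values vanish.
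\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Gan, Gross and Prasad predicted in \cite{GGP} which non-tempered representations of a pair of classical groups carry a non-zero period. For general linear groups over local fields of characteristic zero, the prediction has been confirmed by Gurevich, Chan, Chen--Chen and Boisseau \cite{Gur,Chan,CC,Boi}. Over number fields, Boisseau \cite{Boi} proved the direction that starts from a relevant parameter. Here we treat all parameters at once, starting from the period integral itself. Throughout, $F$ is a number field with adele ring $\bA$, $L$-functions are completed, and automorphic forms are $K$-finite.

\subsection{The global conjecture}

\subsubsection{Statement and known cases}

Let $G=\GL_n\times\GL_{n+1}$, let $H=\GL_n$ be embedded diagonally, and set $[H]=H(F)\backslash H(\bA)$. The period $\cP_H(\varphi)=\int_{[H]}\varphi(h)\,dh$ of an automorphic form on $G$ usually diverges.

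Let $\Pi=\Pi_n\boxtimes\Pi_{n+1}$ be of Arthur type, that is, induced from a discrete automorphic representation of a Levi subgroup. Its parameter $\psi=(\psi_n,\psi_{n+1})$ is \emph{relevant} if
\begin{equation}\label{eq:relevant}
\psi_n=\sum_i\sigma_{1,i}\boxtimes S_{d_{1,i}}+\sum_j\sigma_{2,j}^\vee\boxtimes S_{d_{2,j}-1},\qquad
\psi_{n+1}=\sum_i\sigma_{1,i}^\vee\boxtimes S_{d_{1,i}-1}+\sum_j\sigma_{2,j}\boxtimes S_{d_{2,j}}
\end{equation}
for some unitary cuspidal $\sigma_{k,i}$ and integers $d_{k,i}\geq1$. Set
\[
\cL(s,\psi)=\frac{L(s+\frac12,\Pi_n\times\Pi_{n+1})\,L(s+\frac12,\Pi_n^\vee\times\Pi_{n+1}^\vee)}{L(s+1,\Pi_n\times\Pi_n^\vee)\,L(s+1,\Pi_{n+1}\times\Pi_{n+1}^\vee)}.
\]
The conjecture \cite[Conjecture 9.1]{GGP}, in the form given in \cite[\S1.1.1]{Boi}, asks for a regularization of $\cP_H$ which is non-zero on $\Pi$ exactly when $\psi$ is relevant, every $\Pi_v$ is $H(F_v)$-distinguished, and the value of $\cL(s,\psi)$ at $s=0$ is non-zero. That value must itself be regularized, since the denominator has a double pole even for cuspidal $\Pi$.

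The cuspidal case is \cite{JPSS} and the tempered case is due to Ichino and Yamana \cite{IY}. For relevant $\psi$, Boisseau defines a linear form on $\Pi$ as a residue of Zeta integrals, factors it, and decides when it vanishes \cite[\S1.1.3]{Boi}. The residue is taken along a subspace read off from \eqref{eq:relevant}. His construction therefore attaches no period to the other parameters.

\subsubsection{Truncated periods}

Let $\cC\subset\rr^{2n}$ be the cone of $T=(T^+,T^-)$ with $T_1^\pm>\dots>T_n^\pm>0$. For $X\in\rr^n$ and $1\leq k\leq n$ set
\[
S_k^\pm=T_1^\pm+\dots+T_k^\pm,\qquad \varpi_k^+(X)=X_1+\dots+X_k,\qquad \varpi_k^-(X)=-(X_{n-k+1}+\dots+X_n).
\]
With $H_0:H(\bA)\to\rr^n$ the Iwasawa height, define
\[
[H]^T=\{h\in[H]\mid \varpi_k^\pm(H_0(\gamma h))\leq S_k^\pm\ \text{ for all }\gamma\in H(F),\text{ all }k\text{ and both signs}\}.
\]
These compact sets exhaust $[H]$. They are Arthur's truncated domains, adapted so that the centre is cut off at both ends. By Proposition~\ref{prop:asymptotic}, there is a unique exponential polynomial $J^T(\varphi)$ in $T$ such that
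\begin{equation}\label{eq:asymptotic}
\int_{[H]^T}\varphi(h)\,dh=J^T(\varphi)+O(e^{-N\|T\|})\quad\text{for every }N,
\end{equation}
as $T\to\infty$ along any ray in $\cC$. We write $p_\varphi(T)$ for its purely polynomial part.

\subsubsection{The main result}

For $\rho$ cuspidal and not necessarily unitary, set $\rho[s]=\rho|\det|^s$, and let $m_k(\rho)$ be the multiplicity of $\rho$ in the cuspidal support of $\Pi_k$. Define
\begin{equation}\label{eq:delta}
\delta=\sum_\rho m_n(\rho^\vee)\big(m_{n+1}(\rho[\tfrac12])+m_{n+1}(\rho[-\tfrac12])\big)-\sum_{k=n,n+1}\ \sum_\rho m_k(\rho)\,m_k(\rho[1]).
\end{equation}
We realize $\Pi$ as the image of $\phi\mapsto E^\natural(\phi)$, the leading term of the Eisenstein series on its standard module (Proposition~\ref{prop:Eis}). We denote by $Z_v^\natural$ the normalized local Zeta integrals on that module, and by $L^*(\frac12,\Pi)$ the leading Laurent coefficient of $L(s,\Pi_n\times\Pi_{n+1})$ at $\frac12$, with the sign fixed in \S\ref{subsec:leading}. Let $S_\psi$ be the centralizer of $\psi$. Its dimension is the sum of the squares of the multiplicities in $\psi_n$ and in $\psi_{n+1}$.

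\begin{theorem}\label{thm:main}
Let $\Pi$ be any automorphic representation of Arthur type of $G$, and let $T\in\cC$.
\begin{enumerate}
\item The limit $\cP_H^*(\varphi)=\lim_{t\to\infty}t^{-\delta}p_\varphi(tT)$ exists and is an $H(\bA)$-invariant linear form on $\Pi$. Changing $T$ multiplies it by a positive constant. It equals $\cP_H$ if this integral converges absolutely on $\Pi$, and it equals the Ichino--Yamana period if $\psi$ is tempered.
\item If $\psi$ is not relevant, then $p_\varphi=0$ for every $\varphi\in\Pi$.
\item If $\psi$ is relevant, then $\cL^*(\psi)=\lim_{s\to0}s^{2\delta-\dim S_\psi}\cL(s,\psi)$ is finite. It is non-zero if and only if $L(\frac12,\sigma_{1,i}\times\sigma_{2,j})\neq0$ whenever $d_{1,i}=d_{2,j}$. If $\cL^*(\psi)=0$ then $\cP_H^*=0$. Otherwise
\[
\cP_H^*(E^\natural(\phi))=V(T)\,L^*(\tfrac12,\Pi)\prod_vZ_v^\natural(\phi_v),\qquad\phi=\otimes_v\phi_v,
\]
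where $V$ is an explicit homogeneous polynomial of degree $\delta$, positive on $\cC$.
\end{enumerate}
Consequently, $\cP_H^*\neq0$ if and only if $\psi$ is relevant, every $\Pi_v$ is distinguished and $\cL^*(\psi)\neq0$.
\end{theorem}

\subsection{Isobaric representations and derivatives of $L$-functions}

Unitarity can be dropped altogether. Let $\Pi$ be any isobaric representation of $G$. We call it \emph{relevant} if
\begin{equation}\label{eq:ineq}
\min\big(m_k(\rho[-\tfrac12]),\,m_k(\rho[\tfrac12])\big)\leq m_{k'}(\rho^\vee)\qquad\text{for all }\rho\text{ and }\{k,k'\}=\{n,n+1\}.
\end{equation}
For Arthur type this is equivalent to \eqref{eq:relevant} (Lemma~\ref{lem:strings}). The map $E^\natural$ is still defined and non-zero, and its image has $\Pi$ as its only irreducible quotient. In \eqref{eq:mu} we define an integer $\mu$. It counts the zeros of the cuspidal factors of $L(\frac12,\Pi_n\times\Pi_{n+1})$ that are not absorbed by the normalization of $E^\natural$.

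\begin{theorem}\label{thm:isobaric}
Let $\Pi$ be isobaric and let $\varphi=E^\natural(\phi)$ with $\phi=\otimes_v\phi_v$.
\begin{enumerate}
\item If $\Pi$ is not relevant, then $p_\varphi=0$.
\item If $\Pi$ is relevant, then $\mu\geq0$ and
\[
p_\varphi(T)=V(T)\,L^*(\tfrac12,\Pi)\prod_vZ_v^\natural(\phi_v)+(\text{terms of degree}<\delta-\mu),
\]
where $V$ is the homogeneous polynomial of degree $\delta-\mu$ given by \eqref{eq:V}. If $\mu>\delta$ then $p_\varphi=0$.
\item If $\Pi$ is relevant and $\mu=0$, then $V>0$ on $\cC$.
\end{enumerate}
\end{theorem}

When $0<\mu\leq\delta$, we do not determine in general whether $V$ is zero. It need not be, as \S\ref{subsec:example} shows.

\subsection{Remarks on Theorems~\ref{thm:main} and~\ref{thm:isobaric}}

\subsubsection{The converse is not a local statement}

Let $\sigma$ be the adjoint lift to $\GL_3$ of a Hecke--Maass cusp form of level one. Every local parameter of $\sigma$ has the trivial character as a summand. So $(1\boxtimes S_2,\ \sigma\boxtimes S_1)$ is relevant at every place, hence everywhere distinguished by \cite[\S1.2.2]{Boi}, although it is not relevant. This familiar example shows that the local conjecture cannot give part 2 of Theorem~\ref{thm:main}.

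\subsubsection{Relation with earlier regularizations}

The periods of \cite{IY} and \cite{Zyd}, which follow the method of \cite{JLR}, require that no exponent of $\varphi$ be critical. Under that assumption, their vanishing on non-generic forms is proved in \cite{IY}. The assumption fails as soon as $\psi$ contains one matched pair of \eqref{eq:relevant} with $d\geq2$, whether or not $\psi$ is relevant.

When $\cP_H^*\neq0$, it is proportional to Boisseau's linear form, since both are multiples of $\prod_vZ_v^\natural$. Thus his residue measures the divergence of the integral over $[H]$. He has also shown in \cite{Boi2} that the spectral expansion of the period of a Schwartz function involves only relevant data, in a generalized sense. Our results concern the integrals of individual automorphic forms.

\subsubsection{The meaning of $\delta$}

For relevant $\psi$, the two sums in \eqref{eq:delta} are the dimensions of the source and target of the moment map whose generic fibre is the variety of correlators of \cite[\S4]{GGP}. So $\delta$ is the dimension of this variety. It is observed in \cite[\S1.3.1]{Boi} that the sum over fixed points in \cite{BZSV} loses its meaning here, because the correlators are infinite in number. On the automorphic side, their dimension reappears as the degree of $p_\varphi$.

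\subsection{About the proofs}

We use the Maass--Selberg relation and the residue formula of \cite[\S4]{Boi}. They express $J^T$ of a cuspidal Eisenstein series as a sum over partial matchings between the cuspidal supports of $\Pi_n$ and $\Pi_{n+1}$. If $\Pi$ is not relevant, a pigeonhole argument kills every term that could contribute to $p_\varphi$.

If $\Pi$ is relevant, the terms have poles which cancel in the sum, as for Arthur's $(G,M)$-families \cite{Art} or in the moment recipe of \cite{CFKRS}. To leading order, all terms are multiples of the same linear form. It remains to show that a signed sum of rational functions has a non-zero limit. We rewrite this limit as a sum of integrals of volumes of graded Springer fibres.

\subsection{Two examples}\label{subsec:example}

For the trivial representation, $\delta=1$ and $V=S_n^++S_n^-$. This is the length of the interval covered by $\log|\det|$ on $[H]^T$.

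Now let $f$ be unitary cuspidal on $\GL_2$, let $n=4$, and take
\[
\psi_4=1\boxtimes S_2+f^\vee\boxtimes S_1,\qquad\psi_5=1\boxtimes S_1+f\boxtimes S_2.
\]
Then $\delta=2$ and $\mu=\operatorname{ord}_{s=1/2}L(s,f)$. We check in \S\ref{subsec:check} that
\begin{equation}\label{eq:example}
V=\pm\big((T_1^+-T_3^+)-(T_1^--T_3^-)\big)\ \text{ if }\mu=1,\qquad V=-2\ \text{ if }\mu=2.
\end{equation}
If $f$ comes from an elliptic curve of analytic rank two, then $p_\varphi$ is constant in $T$, and it defines a non-zero invariant linear form governed by $L''(\frac12,f)$. Hence the last assertion of Theorem~\ref{thm:main} becomes false if $\cP_H^*$ is replaced by the constant term of $p_\varphi$, or by its top non-zero coefficient.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} sets up the combinatorics and recalls what we use from \cite{Boi}. We define $E^\natural$ in \S\ref{sec:Eis} and compute truncated periods in \S\ref{sec:periods}. The positivity statement is proved in \S\ref{sec:positive}, and the theorems in \S\ref{sec:proofs}.

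\section{Preliminaries}\label{sec:prelim}

\subsection{Letters, segments and strings}

Fix an isobaric $\Pi$. It is the unique irreducible quotient of its standard module $\cA_{P,\sigma,\nu}(G)$, induced from $\boxtimes_{p\in I}\rho_p$ with $\rho_p=\sigma_p[\nu_p]$. Here $I=I_n\sqcup I_{n+1}$, each $\sigma_p$ is cuspidal on some $\GL_{r_p}$ with central character trivial on $\rr_{>0}$, and $\Re\nu_p$ is non-increasing along $I_n$ and along $I_{n+1}$. We write the variable of Eisenstein series as $\lambda=\nu+z$ with $z\in\cc^I$.

Elements of $I$ are called \emph{letters}, and those of $I_k$ have \emph{colour} $k$. Two letters of one colour are \emph{twins} if $\rho_p=\rho_q$. We arrange that twins are consecutive. For letters of one colour we draw an \emph{arrow} $p\to q$ if $\rho_q=\rho_p[1]$. A pair $\{p,q\}$ of different colours is \emph{left critical} if $\rho_q=\rho_p^\vee[-\frac12]$, and \emph{right critical} if $\rho_q=\rho_p^\vee[\frac12]$. We set $u_{pq}=-(z_p+z_q)$ in the first case and $u_{pq}=z_p+z_q$ in the second. Thus $\delta$ is the number of critical pairs minus the number of arrows.

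Number each class of twins $1,2,\dots$. An arrow between letters with the same number is a \emph{step}, and a maximal chain of steps is a \emph{segment}. There are $\min(m_k(\rho),m_k(\rho[1]))$ steps of colour $k$ from $\rho$ to $\rho[1]$. For $\Pi$ of Arthur type, the segments are the cuspidal supports of the Speh factors. Let $\fa\subset\cc^I$ be the space of $z$ that are constant on each segment.

Join two letters with the same number if they form a critical pair. The connected components are called \emph{strings}. A string is a path whose letters alternate in colour and whose edges are alternately left and right critical.

\begin{lem}\label{lem:strings}
Condition \eqref{eq:ineq} holds if and only if every segment lies in a string. For $\Pi$ of Arthur type, it is equivalent to \eqref{eq:relevant}.
\end{lem}

\begin{proof}
A step with number $i$ from $\rho[-\frac12]$ to $\rho[\frac12]$ exists when $i$ is at most the left side of \eqref{eq:ineq}. It lies in a string when $i$ is also at most the right side. This proves the first claim. In that case each string is a single letter or the union of two interlaced segments. For Arthur type both segments are centred on the unitary axis, so their lengths differ by one, which gives \eqref{eq:relevant}. Conversely, \eqref{eq:relevant} provides each step with its own intermediate letter of the other colour.
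\end{proof}

\subsection{Leading forms of $L$-factors}\label{subsec:leading}

For distinct letters set
\[
L_{p,q}(z)=\begin{cases}L(1+z_p-z_q,\rho_p\times\rho_q^\vee)&\text{if the colours agree},\\ L(\frac12+z_p+z_q,\rho_p\times\rho_q)&\text{otherwise}.\end{cases}
\]
Recall that $L(s,\sigma_p\times\sigma_q^\vee)$ has all its zeros in $0<\Re s<1$. It is entire unless $\sigma_p=\sigma_q$, in which case its poles are simple and lie at $0$ and $1$.

Put $(\tau_p,x_p)=(\rho_p,z_p)$ for $p\in I_{n+1}$, and $(\tau_p,x_p)=(\rho_p^\vee[\frac12],-z_p)$ for $p\in I_n$. The class of $\tau_p$ modulo integral twists is the \emph{line} of $p$. We fix a total order on the lines. Each $L_{p,q}$ is a function of $x_p-x_q$. At $z=0$ it can have a pole only if $p$ and $q$ are on the same line, and a zero only if they are not. We define its \emph{leading form} to be
\begin{itemize}
\item $(z_p-z_q)^{-1}$ for twins, $(z_q-z_p)^{-1}$ if $p\to q$, and $u_{pq}^{-1}$ for a critical pair;
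\item $(\pm(x_p-x_q))^k$ if $L_{p,q}$ vanishes to order $k\geq1$, with the sign $+$ when the line of $p$ comes first;
\item $1$ in all other cases.
\end{itemize}
The first rule replaces $L(s)$ by $1/(s-1)$ near $1$ and by $-1/s$ near $0$, so it is compatible with the functional equation. The quotient of $L_{p,q}$ by its leading form is a \emph{unit}, meaning that it is holomorphic and non-zero at $z=0$. The product of the values at $0$ of these units over $I_n\times I_{n+1}$ is $L^*(\frac12,\Pi)$.

\subsection{Arrangements}

An \emph{arrangement} $a$ is an ordered partition of a set of letters into blocks. We write $p\prec q$ if $p,q$ have the same colour and the block of $p$ is strictly earlier. A Weyl element $w$ permuting the letters of each colour is viewed as an arrangement into singletons. For a set of letters $B$, and for an arrangement $a$, set
\[
e_B=\prod_{\substack{p\to q\\p,q\in B}}(z_q-z_p),\qquad b_a=\prod_{p\prec q}L_{p,q},\qquad
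\kappa_a=\prod_{\substack{p\prec q\\q\to p}}(z_p-z_q)\prod_{\substack{p\prec q\\\text{twins}}}(z_p-z_q)^{-1}.
\]
Let $\zeta_a$ be the product of the leading forms of the factors of $b_a$ that vanish at $0$. By definition, for an arrangement of $I$,
\begin{equation}\label{eq:unit}
e_I\,b_a=\kappa_a\,\zeta_a\prod_{B\text{ block of }a}e_B\cdot(\text{a unit}).
\end{equation}

Let $w_*$ list the segments by non-increasing real part of their midpoints, with the letters of each segment in the order of its steps. Let $\eta_\emptyset$ be the product of the leading forms of the vanishing $L_{p,q}$ with $(p,q)\in I_n\times I_{n+1}$. We set
\begin{equation}\label{eq:mu}
D=\zeta_{w_*}|_\fa,\qquad\mu=\deg\eta_\emptyset-\deg D.
\end{equation}

\begin{lem}\label{lem:divide}
Assume that for every step $p\to p'$, and every letter $q$ of the same colour in another segment, we have $p\prec q$ or $q\prec p'$. Then the linear factors of $D$ occur among those of $\zeta_a|_\fa$, with the same signs and at least the same multiplicities.
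\end{lem}

\begin{proof}
Fix two segments of one colour. A factor $L_{p,q}$ with one letter in each can vanish only if $0<\Re(\nu_q-\nu_p)<1$. Such $(p,q)$ are the consecutive pairs of a chain $c_0,\dots,c_l$ which alternates between the segments, and in which each $c_{i-1}\to c_{i+1}$ is a step. By the functional equation, all the $L_{c_{i-1},c_i}$ have the same leading form on $\fa$. By hypothesis, $b_a$ contains at least one of any two consecutive such factors, hence at least $\lfloor l/2\rfloor$ of them.

The product $b_{w_*}$ contains every other factor. If $l$ is odd, the segment of $c_l$ both begins and ends higher than that of $c_0$, so it comes first and $L_{c_0,c_1}$ is omitted. Thus $b_{w_*}$ contains exactly $\lfloor l/2\rfloor$ of them.
\end{proof}

\begin{lem}\label{lem:flag}
Let $a$ be an arrangement of $I$ with a distinguished block $B_0$, possibly empty. Attach strictly decreasing real numbers to its blocks, and write $t_p$ for the number of the block containing $p$. Set
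\[
\Phi_a(z,t)=\sum_{a'}\kappa_{a'}\,e_{B_0(a')}\exp\Big(\sum_pr_pt_p(a')z_p\Big),
\]
where $a'$ runs over the distinct arrangements obtained from $a$ by permuting twins. Then $\Phi_a$ is entire in $z$ and $\Phi_a(0,t)\geq0$. The inequality is strict if no step of $a$ goes to an earlier block and no step lies inside $B_0$.
\end{lem}

\begin{proof}
Let $U$ be the vector space with basis $I$, graded by the classes of twins. Let $\mathsf E$ be the space of endomorphisms spanned by the arrows. Let $y\in\mathsf E$ be the sum of the steps. All composites of components of $y$ have maximal rank, so its orbit under the graded automorphisms of $U$ is open.

Let $\mathcal B$ be the variety of graded flags $U=U^1\supset U^2\supset\cdots$ in which $U^i/U^{i+1}$ has the graded dimension of the $i$-th block. It is a product of partial flag varieties. Let $\mathcal V$ be the quotient of the trivial bundle $\mathsf E$ by the subbundle of elements that preserve the flag and act by zero on the piece of $B_0$. The torus-fixed points are the arrangements $a'$. At such a point, the Euler class of $\mathcal V$ divided by that of the tangent space is $\kappa_{a'}e_{B_0(a')}$. By the localization formula \cite{AB}, $\Phi_a$ is the equivariant integral $\int_{\mathcal B}c_{\mathrm{top}}(\mathcal V)e^\omega$, where $\omega$ restricts to $\sum r_pt_pz_p$. The real class $\omega$ is ample, because $t$ decreases and $r_p$ is constant on twins.

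By Bertini's theorem and the openness of its orbit, $y$ defines a transverse section of $\mathcal V$. So $\Phi_a(0,t)$ is the $\omega$-volume of its zero locus. Under the last hypothesis, this locus contains the flag of $a$.
\end{proof}

\subsection{Rankin--Selberg parabolic subgroups and regularized periods}\label{subsec:recall}

A Rankin--Selberg parabolic subgroup $Q$ of $G$ (see \cite[\S4.1]{Boi}) is given by cutting $\{1,\dots,n\}$ into intervals: some left blocks, a possibly empty middle block $B_0$, and some right blocks. Its Levi factor is $\GL_{|B_0|}\times\GL_{|B_0|+1}\times\prod_{B\neq B_0}\GL_{|B|}^2$. Let $\fz_Q\subset\rr^n$ be the space of vectors that are constant on each block and zero on $B_0$. Let $X\mapsto X_Q$ be the orthogonal projection onto it. The cone $\fz_Q^+$ is where the constants strictly decrease, counting the value $0$ for $B_0$.

A \emph{break} of $Q$ is a form $\varpi_k^+$ with $k$ the total size of some initial left blocks, or a form $\varpi_k^-$ with $k$ the total size of some final right blocks. The breaks correspond to the pairs $(B,B')$ of consecutive blocks. They factor through $X\mapsto X_Q$ and are coordinates on $\fz_Q$, which gets the corresponding Lebesgue measure. For $\xi=(\xi_B)$ with $\xi_{B_0}=0$, we have
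\[
\langle\xi,X\rangle:=\sum_B\xi_B\sum_{i\in B}X_i=\sum_{(B,B')}(\xi_B-\xi_{B'})\,\varpi_{B,B'}(X),\qquad\text{and we set}\quad\theta_Q(\xi)=\prod_{(B,B')}(\xi_B-\xi_{B'}).
\]
Let $Y_Q\in\fz_Q$ be the point where each break $\varpi_k^\pm$ equals $S_k^\pm$. The linear map $T\mapsto Y_Q$ is onto, it sends $\cC$ into $\fz_Q^+$, and $(Y_R)_Q=Y_Q$ for $R\subset Q$.

We use the measures of \cite{Boi} and the following results. Write $b=b_1$ for the initial order of the letters.

\begin{enumerate}
\item[(A)] The intertwining operators satisfy $b\,M(w,\lambda)=b_w\,N(w,\lambda)$, where $N(w,\lambda)$ is holomorphic and non-zero at $\nu$ (\cite[\S I]{MW89}, \cite[\S3.3]{Boi}). If $s$ exchanges two adjacent twins, then $M(s,\lambda)=-1$ where their coordinates agree \cite[Proposition 6.3]{KS}. Hence $N(s,\lambda)=1$ there.
\item[(B)] The regularized period of $E(\phi,\lambda)$ is $b^{-1}\prod_{I_n\times I_{n+1}}L_{p,q}\cdot Z^\natural(\phi,\lambda)$, where $Z^\natural=\prod_vZ_v^\natural$ (\cite{IY}, \cite[\S4.4]{Boi}). The form $Z^\natural$ is $H(\bA)$-invariant. It is holomorphic and non-zero at $\nu$ (\cite[\S4.4.2, \S6.1.4]{Boi}, after \cite{JPSS,Jac}).
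\item[(C)] Fix a sufficiently positive $T_0\in\rr^n$. Zydor's truncation operators satisfy
\[
\varphi(h)=\sum_Q\ \sum_{\gamma\in Q_H(F)\backslash H(F)}1_{\fz_Q^+}\big((H_0(\gamma h)-T_0)_Q\big)\,\Lambda^{T_0,Q}\varphi(\gamma h)
\]
almost everywhere, where $Q_H=Q\cap H$. The function $\Lambda^{T_0,Q}\varphi$ is left invariant under the unipotent radical of $Q_H$. It decays rapidly on the part of the Levi factor where $(H_0)_Q=0$ (\cite{Zyd}, \cite[\S4.3.2]{Boi}).
\item[(D)] Each summand $w$ of the constant term of $E(\phi,\lambda)$ along $Q$ has a regularized period $\cP^Q(\phi,\lambda,w)$. After averaging over the maximal compact subgroup of $H(\bA)$, it is the product of the regularized Rankin--Selberg period on the middle block and of the regularized diagonal periods on the other blocks. The diagonal periods are invariant, and on cusp forms they are Petersson pairings (\cite{Zyd}, \cite[\S4.3.5--4.3.6]{Boi}).
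\item[(E)] Let $\{p,q\}$ be critical, and let $(Q,w)$ have $\{p,q\}$ as its only outer block, on the corresponding side. On the hyperplane $u_{pq}=0$, the period $\cP^Q(\phi,\lambda,w)$ equals $u_{pq}$ times the period in (B) \cite[\S4.5.2]{Boi}.
\end{enumerate}

\section{Normalized Eisenstein series}\label{sec:Eis}

\begin{prop}\label{prop:Eis}
The family $e_I\,b\,E(\phi,\nu+z)$ is holomorphic at $z=0$, and its restriction to $\fa$ is divisible by $D$. The value $E^\natural(\phi)$ of the quotient at $0$ defines a non-zero intertwining map. If $\Pi$ is of Arthur type, its image is isomorphic to $\Pi$.
\end{prop}

\begin{proof}
A meromorphic family of automorphic forms is holomorphic when its cuspidal components are \cite[I.4.10]{MW95}. The cuspidal components of $e_IE$ are sums of terms $e_Ib_wb^{-1}N(w,\lambda)\phi$. These are holomorphic by \eqref{eq:unit}, because $b$ has no vanishing factor and has a simple pole along each twin hyperplane $z_p=z_q$. The function $b$ has no other pole near $0$. By (A) and its functional equations, $E$ vanishes on the twin hyperplanes. Hence $e_IbE$ is holomorphic.

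By \eqref{eq:unit}, its cuspidal components are sums of terms
\begin{equation}\label{eq:constant}
\kappa_w\,\zeta_w\,\phi_w(z)\,e^{\langle w\lambda,X\rangle},
\end{equation}
where $X$ is the height along the relevant parabolic subgroup and $\phi_w(z)$ is a unit times $N(w,\lambda)\phi$. On $\fa$, the factor $\kappa_w$ vanishes unless every step goes forward. For the remaining $w$, Lemma~\ref{lem:divide} shows that $D$ divides $\zeta_w$. The denominators of the $\kappa_w$ are prime to $D$. This proves the divisibility.

Restrict to a generic line of $\fa$ and take constant terms in the Laurent expansions. The part of the result with cuspidal support $w_*\sigma$ and exponent $w_*\nu$ comes from the $w$ obtained from $w_*$ by permuting twins. For these, $\phi_w(0)=\phi_{w_*}(0)$ by (A). If $\kappa_w|_\fa\neq0$, then $\zeta_w|_\fa=D$, as the degrees agree. This part is therefore $e^{\langle w_*\nu,X\rangle}$ times a polynomial in $X=(r_pt_p)$ whose top-degree term is $\Phi_{w_*}(0,t)\,\phi_{w_*}(0)$. By Lemma~\ref{lem:flag} and (A), it is non-zero for some $\phi$.

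Finally let $\Pi$ be induced from the discrete representation $\pi$. Group the letters into segments by the functional equation, and take residues. On $\fa$, our family becomes $f(z)E(\varphi_z,z)$, where $f$ is a scalar meromorphic function and $\varphi_z$ is a holomorphic family in the representation induced from $\pi$. The map $\phi\mapsto\varphi_0$ is the projection onto the irreducible $\Pi$ (\cite{MW89}, \cite[\S3.2, \S3.4]{Boi}). As it is surjective, on each $K$-type every holomorphic family in $\Pi$ lifts near $0$ to a holomorphic family of $\phi$'s. So $f(z)E(\cdot,z)$ is holomorphic, and $E^\natural(\phi)$ depends only on $\varphi_0$.
\end{proof}

\section{Truncated periods}\label{sec:periods}

\subsection{The asymptotic expansion}

Let $C_Q$ be the set of $Z\in T_{0,Q}+\fz_Q^+$ such that $\varpi(Z)\leq\varpi(Y_Q)$ for every break $\varpi$ of $Q$. It is a polytope of diameter $O(\|T\|)$. For $T$ large along a ray of $\cC$, set
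\[
J^T(\varphi)=\sum_Q\int_{Q_H(F)\backslash H(\bA)}1_{C_Q}(H_0(h)_Q)\,\Lambda^{T_0,Q}\varphi(h)\,dh.
\]
These integrals converge by (C). They depend holomorphically on $\varphi$ in holomorphic families of Eisenstein series, as in \cite[\S4.3.6]{Boi}. The function $1_{C_Q}$ is Arthur's $\Gamma_Q(\cdot-T_{0,Q},Y_Q-T_{0,Q})$, so $J^T(\varphi)$ is an exponential polynomial in $T$ by \cite[\S4.2]{Boi}.

\begin{prop}\label{prop:asymptotic}
The estimate \eqref{eq:asymptotic} holds for every automorphic form $\varphi$.
\end{prop}

\begin{proof}
Insert (C) in the integral over $[H]^T$ and unfold. In the term of $Q$, write $h=uamk$ with $u$ unipotent, $a$ central in the Levi factor, $Z=H_0(a)\in T_{0,Q}+\fz_Q^+$, and $m$ in a Siegel set with $H_0(m)_Q=0$. If $h\in[H]^T$, then $Z\in C_Q$. We claim that the converse holds when $\|H_0(m)\|\leq\epsilon\|T\|$, for $\epsilon$ small and $T$ large.

Put $X=H_0(h)$. By the Bruhat decomposition, $\varpi_k^+(H_0(\gamma h))$ is at most the sum of the $k$ largest coordinates of $X$. Suppose that this sum exceeds $S_k^+$, while $Z\in C_Q$. The sequence $\varpi_j^+(Z)$ is linear between left breaks, and non-increasing up to $O(1)$ after the last one. The sequence $S_j^+$ is concave and increasing. Thus $\varpi_j^+(Z)\leq S_j^++O(1)$ for all $j$, whereas $\varpi_k^+(Z)\geq S_k^+-O(\epsilon\|T\|)$. Subtracting, we obtain
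\[
Z_k\geq T_k^+-O(\epsilon\|T\|),\qquad Z_{k+1}\leq T_{k+1}^++O(\epsilon\|T\|)\quad(\text{if }k<n).
\]
So $\varpi_k^+$ is a break of $Q$, and the $k$ largest coordinates of $X$ are the first $k$. Their sum is $\varpi_k^+(Z)\leq S_k^+$, a contradiction. The forms $\varpi_k^-$ are treated symmetrically, and the claim follows.

The error is therefore an integral over $Z\in C_Q$ and $\|H_0(m)\|>\epsilon\|T\|$. The constant term $\varphi_Q$ is finite under the centre of the Levi factor. Hence by (C) the integrand is $O(e^{c\|T\|}e^{-N\|H_0(m)\|})$ for every $N$, with $c$ independent of $N$. This gives \eqref{eq:asymptotic}.
\end{proof}

\subsection{The sum over matchings}

A \emph{matching} $\m$ is an arrangement with a distinguished middle block $B_0$, whose other blocks are pairs $\{p,q\}$ of different colours with $\sigma_q=\sigma_p^\vee$. A matching of $I$ determines a pair $(Q,w)$, in which the block $\{p,q\}$ has size $r_p$. We put $\xi_{\{p,q\}}=\lambda_p+\lambda_q\pm\frac12$, with $+$ on the left of $B_0$ and $-$ on the right. We abbreviate $\cP_\m=\cP^Q(\phi,\lambda,w)$, $\theta_\m=\theta_Q(\xi)$ and $Y_\m=Y_Q$. The matching with $B_0=I$ is denoted by $\emptyset$.

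\begin{prop}\label{prop:sum}
For $\lambda$ in general position,
\begin{equation}\label{eq:sum}
J^T(E(\phi,\lambda))=\sum_\m\cP_\m\,\frac{e^{\langle\xi,Y_\m\rangle}}{\theta_\m}.
\end{equation}
Moreover, $b\,\cP_\m$ is a holomorphic multiple, near $z=0$, of $c_\m:=b_\m\prod_{p\in B_0\cap I_n,\ q\in B_0\cap I_{n+1}}L_{p,q}$.
\end{prop}

\begin{proof}
In the notation of \cite[\S4.2]{Boi}, the Fourier transform of $\Gamma_R$ gives
\[
\int_{C_R}e^{\langle\xi,Z\rangle}dZ=\sum_{Q\supset R}\varepsilon_R^Q\,\frac{e^{\langle\xi,T_{0,R}-T_{0,Q}\rangle}}{\hat\theta_R^Q(\xi)}\cdot\frac{e^{\langle\xi,Y_Q\rangle}}{\theta_Q(\xi)}.
\]
Insert this in the definition of $J^T$ and sum first over $R\subset Q$. The inner sum is the expression of $\cP^Q$ by truncated periods in \cite[\S4.3.6]{Boi}. We obtain \eqref{eq:sum} with a sum over all pairs $(Q,w)$. An invariant diagonal period vanishes when one of its arguments is a proper Eisenstein series with generic parameter, because the infinitesimal characters do not match. So by (D) only matchings contribute.

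By (A), the intertwining operator in $b\,\cP_\m$ contributes $b_w$. The letters of $B_0$ keep their dominant order, so (B) applies to the middle block. It removes the factors of $b_w$ internal to $B_0$, and adds the $L_{p,q}$ between the two colours of $B_0$. All that remains is holomorphic.
\end{proof}

\subsection{Critical matchings}

Call $\m$ \emph{critical} if its left blocks are left critical and its right blocks are right critical. This means that $\xi=0$ at $z=0$. As $T\mapsto Y_\m$ is onto, these are exactly the terms of \eqref{eq:sum} whose exponent in $T$ vanishes at $z=0$. For critical $\m$, let $\eta_\m$ be the product of the leading forms of the vanishing factors of $c_\m$, and set
\[
R_\m=\frac{\kappa_\m\,e_{B_0}}{\theta_\m\prod_{\{p,q\}\subset B_0\text{ critical}}u_{pq}}.
\]
By \eqref{eq:unit} and Proposition~\ref{prop:sum}, there is a function $h_\m$, holomorphic at $0$, such that
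\begin{equation}\label{eq:term}
e_I\,b\,\cP_\m/\theta_\m=R_\m\,\eta_\m\,h_\m.
\end{equation}

\begin{lem}\label{lem:move}
Let $\m'$ be obtained from a critical $\m$ by moving a critical pair $\{p,q\}\subset B_0$ to a new block next to the middle, on its own side. On the hyperplane $u_{pq}=0$ we have
\[
u_{pq}R_{\m'}=-u_{pq}R_\m,\qquad\eta_{\m'}=\eta_\m,\qquad h_{\m'}=h_\m.
\]
Hence, for every critical $\m$, the function $R_\m$ is homogeneous of degree $-\delta$, we have $\deg\eta_\m=\deg\eta_\emptyset$, and $h_\m(0)=L^*(\frac12,\Pi)Z^\natural(\phi,\nu)$.
\end{lem}

\begin{proof}
Let $p'$ be another letter of $B_0$ with the colour of $p$. Passing from $c_\m$ to $c_{\m'}$ replaces $L_{q,p'}$ by $L_{p,p'}$ for a left move, and by $L_{p',p}$ for a right move. On $u_{pq}=0$, the old and new factors are related by the functional equation in the first case, and are equal in the second. Also $x_p=x_q$ there, and $p,q$ are on one line. So the two factors have the same leading form on the hyperplane. The same holds with $p$ and $q$ exchanged. The only other change is the removal of $L_{p,q}$, whose leading form is $u_{pq}^{-1}$.

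On the hyperplane, this gives $\eta_{\m'}=\eta_\m$ and $\theta_{\m'}R_{\m'}=u_{pq}\theta_\m R_\m$. There we also have $\theta_{\m'}/u_{pq}=-\theta_\m$, which yields the first identity. By (D), and by (E) applied to the middle block, $\cP_{\m'}=u_{pq}\cP_\m$ on the hyperplane. So $h_{\m'}=h_\m$ by \eqref{eq:term}. The last assertions hold for $\emptyset$ by (B), and every critical matching is reached from $\emptyset$ by such moves.
\end{proof}

\section{A positive polynomial}\label{sec:positive}

We now study the elementary function
\[
\cI^T(z)=\sum_{\m\text{ critical}}R_\m(z)\,e^{\langle\xi,Y_\m\rangle}.
\]
Two auxiliary sums will occur. For a set $B$ of letters, let $\cI_B=\sum R_\m$, over the critical matchings of $B$. If $B$ is a disjoint union of critical pairs of one side, let
\[
\cK_B=\sum_a\frac{\kappa_a}{\prod_i(\xi_i-\xi_{i+1})},
\]
where $a$ runs over the arrangements of $B$ into such pairs $\{p_i,q_i\}$, and $\xi_i=z_{p_i}+z_{q_i}$. We call such a $B$ a \emph{ladder} if its letters of one colour form a single chain $p_1\to\dots\to p_l$.

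\begin{lem}\label{lem:blocks}
\begin{enumerate}
\item The function $\cI^T$ is entire, and $\cI_B$ and $\cK_B$ are polynomials.
\item We have $\cK_B=1$ if $B$ is a ladder, and $\cK_B=0$ otherwise.
\item We have $\cI_B=e_B$ if $B$ contains no critical pair, and $\cI_B=0$ otherwise.
\end{enumerate}
\end{lem}

\begin{proof}
1. The terms have simple poles, along three kinds of hyperplanes. Those between twins disappear because the sums are symmetric in twins. Those along $u_{pq}=0$ cancel in pairs by Lemma~\ref{lem:move}. The others are along $z_p+z_q=z_{p'}+z_{q'}$, for adjacent blocks $\{p,q\}$ and $\{p',q'\}$ on one side, with $p,p'$ of one colour. Exchange the two blocks. This changes the sign of the polar factor. On the hyperplane it preserves the exponential and the other factors of $\theta$. It also preserves $\kappa$. Indeed, if $p,p'$ are twins then so are $q,q'$, and two signs cancel. If $p'\to p$ then $q\to q'$, and the factor $z_p-z_{p'}$ is replaced by $z_{q'}-z_q$, which is equal to it on the hyperplane. So these poles cancel too.

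2. Let $\beta(\rho)$ be the multiplicities of the letters of one colour in $B$. Each pair of twins of that colour contributes $-2$ to the degree of $\kappa_a$, and each arrow of that colour contributes $1$. The denominator has degree $\sum\beta(\rho)-1$. Hence $\cK_B$ is homogeneous of degree
\[
1-\sum_\rho\beta(\rho)^2+\sum_\rho\beta(\rho)\beta(\rho[1])=1-\tfrac12\sum_\rho\big(\beta(\rho)-\beta(\rho[1])\big)^2.
\]
This is negative unless $B$ is a ladder, when it is zero. In that case set all $z_{p_i}=0$. Only the order $p_1,\dots,p_l$ survives, and its numerator and denominator are both $\prod(z_{q_i}-z_{q_{i+1}})$.

3. If there is no critical pair, there is a single term. Otherwise add $s$ to all variables of one colour. The numerators do not change, and every denominator contains a factor $\pm u_{pq}$. So the polynomial $\cI_B$ tends to $0$ as $s\to\infty$ for generic $z$, and it must vanish.
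\end{proof}

\begin{prop}\label{prop:positive}
If $\Pi$ is relevant, then $\cI^T(0)>0$ for all $T\in\cC$.
\end{prop}

\begin{proof}
Let $C_Q^0$ be the polytope $C_Q$ for $T_0=0$. For $R\subset Q$, let $\theta_R^Q$ be the product of the factors of $\theta_R$ attached to breaks of $R$ that are not breaks of $Q$. We claim that
\begin{equation}\label{eq:cone}
\frac{e^{\langle\xi,Y_R\rangle}}{\theta_R(\xi)}=\sum_{Q\supset R}\frac1{\theta_R^Q(\xi)}\int_{C_Q^0}e^{\langle\xi,Z\rangle}dZ.
\end{equation}
For suitable $\xi$, the left side is the integral of $e^{\langle\xi,X\rangle}$ over the cone of $X\in\fz_R$ with $\varpi(X)\leq\varpi(Y_R)$ at all breaks of $R$. By Langlands' lemma, each $X\in\fz_R$ determines a unique $Q\supset R$ such that $Z=X_Q$ lies in $\fz_Q^+$ and $\varpi(X)\leq\varpi(Z)$ at all breaks of $R$. Since the sequences $S_k^\pm$ are concave and increasing, $X$ is in the cone if and only if $Z\in C_Q^0$. Integrating over $X-Z$ gives \eqref{eq:cone}.

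Apply \eqref{eq:cone} to each term of $\cI^T$. Choosing $Q$ amounts to merging consecutive blocks of $\m$ into a coarser arrangement $a$. For fixed $a$, the sum over $\m$ factors over the blocks of $a$. Therefore
\[
\cI^T(z)=\sum_a\kappa_a\,\cI_{B_0}\prod_{B\neq B_0}\cK_B\int_{C_{Q(a)}^0}\exp\Big(\sum_pr_pt_pz_p\Big)dZ,
\]
where $t_p$ is the coordinate of $Z$ on the block of $p$. By Lemma~\ref{lem:blocks}, the only $a$ that contribute have ladders as outer blocks and no critical pair in $B_0$. Grouping them modulo permutations of twins, we find
\begin{equation}\label{eq:volume}
\cI^T(0)=\sum_a\int_{C_{Q(a)}^0}\Phi_a(0,t)\,dZ.
\end{equation}
Every term is non-negative by Lemma~\ref{lem:flag}.

It remains to exhibit a positive term. In each string, take the union of the left critical edges. If it is non-empty, it is a ladder. Use these ladders as the first left blocks, in any order. Each remaining letter is the last of its colour in its string, for the order given by the steps. By Lemma~\ref{lem:strings}, it is the last letter of its segment. As long as the remaining letters contain a critical pair, move one such pair to a new block next to the middle, on its own side. The letters left at the end form $B_0$. Every step starts in one of the first ladders, and ends in the same ladder or at a remaining letter. So $\Phi_a(0,t)>0$ by Lemma~\ref{lem:flag}.
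\end{proof}

\section{The global conjecture}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:isobaric}}

Choose a colour $k$, and let $\fa'\supset\fa$ be the space of $z$ that are constant on the segments of colour $k$. Multiply \eqref{eq:sum} by $e_Ib$. Substitute $z=\epsilon_0z^0+\epsilon_1z^1+\epsilon_2z^2$, with $z^0\in\fa$, $z^1\in\fa'$ and $z^2\in\cc^I$ generic. Take the constant term of the Laurent expansion in $\epsilon_2$, and then in $\epsilon_1$. Divide by $D(\epsilon_0z^0)$, and take the constant term in $\epsilon_0$.

By Proposition~\ref{prop:Eis}, the left side becomes $J^T(\varphi)$. Each term on the right becomes a polynomial in $T$ times the value of $e^{\langle\xi,Y_\m\rangle}$ at $z=0$. So $p_\varphi$ is the contribution of the critical terms \eqref{eq:term}.

\subsubsection{Restriction to $\fa'$}

No factor in the denominator of $R_\m$ vanishes identically on $\fa'$. For a step $p\to p'$ of colour $k$, the numerator contains $z_{p'}-z_p$ unless $p\prec p'$. Thus $\m$ survives only if $p\prec p'$ for all these steps.

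Suppose that \eqref{eq:ineq} fails for some $\rho$, and choose $k$ to be the colour for which it fails. Let $\m$ survive, and consider a step $p\to p'$ from $\rho[-\frac12]$ to $\rho[\frac12]$. Since $p\prec p'$, either $p$ is in a left block or $p'$ is in a right block. In both cases, the other letter of that block has colour $k'$ and value $\rho^\vee$. Distinct steps give distinct letters. There are more steps than such letters, which is a contradiction. So no term survives and $p_\varphi=0$. This proves part 1.

\subsubsection{Restriction to $\fa$}

Now let $\Pi$ be relevant, and let $\m$ survive on $\fa'$. A factor of its denominator vanishes on $\fa$ only for adjacent blocks $\{p,q\}$ and $\{p',q'\}$ on one side, in this order, with $p,p'$ in one segment of colour $k$ and $q,q'$ in one segment of colour $k'$. Then $p\to p'$ is a step, so $q'\to q$ is a step. The numerator contains $z_q-z_{q'}$, which equals that factor on $\fa'$ and cancels it.

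Hence $R_\m|_{\fa'}$ has a restriction $\bar R_\m$ to $\fa$. If $\bar R_\m\neq0$, every step either goes strictly forward or joins two adjacent outer blocks. The hypothesis of Lemma~\ref{lem:divide} holds in both cases. Since $\eta_\m$ contains the factors of $\zeta_\m$, the quotient $\eta_\m/D$ is a product of $\mu$ linear forms on $\fa$. In particular it is $1$ if $\mu=0$. Some $\bar R_\m$ is non-zero, because $\cI^T|_\fa\neq0$ by Proposition~\ref{prop:positive}. Therefore $\mu\geq0$.

\subsubsection{The leading term}

We have shown that $p_\varphi(T)$ is the constant term in $\epsilon_0$ of
\[
\sum_{\m\text{ critical}}\bar R_\m\,\frac{\eta_\m}D\,h_\m\,e^{\langle\xi,Y_\m\rangle}\qquad\text{at }z=\epsilon_0z^0.
\]
The factor $\bar R_\m\eta_\m/D$ is homogeneous of degree $\mu-\delta$, and $\xi$ is linear in $z$. So $p_\varphi$ has degree at most $\delta-\mu$, and its part of that degree involves only the values $h_\m(0)$. These are all equal by Lemma~\ref{lem:move}. This proves part 2, with
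\begin{equation}\label{eq:V}
V(T)=\frac1{(\delta-\mu)!}\sum_{\m\text{ critical}}\Big(\bar R_\m\,\frac{\eta_\m}D\,\langle\xi,Y_\m\rangle^{\delta-\mu}\Big)(z^0).
\end{equation}
As $Z^\natural(\cdot,\nu)\neq0$, this sum does not depend on $z^0$. If $\mu=0$, then $V(T)=\cI^T(0)$, and part 3 is Proposition~\ref{prop:positive}.\qed

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\Pi$ be of Arthur type. Part 2 follows from Lemma~\ref{lem:strings} and Theorem~\ref{thm:isobaric}.

\subsubsection{The $L$-values}

Let $A$ be the number of critical pairs, $A'$ the number of arrows, and $M=\sum_{k,\rho}m_k(\rho)^2$. Then $\delta=A-A'$. Also $\dim S_\psi=M-A'$, by the representation theory of $\mathrm{SL}_2$. The numerator of $\cL(s,\psi)$ has order $2(\deg\eta_\emptyset-A)$ at $s=0$. In the proof of Lemma~\ref{lem:divide}, $l$ is now always even. So the denominator has order $2\deg D-A'-M$, and
\[
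\operatorname{ord}_{s=0}\cL(s,\psi)=\dim S_\psi-2\delta+2\mu.
\]
For relevant $\psi$, it follows that $\cL^*(\psi)$ is finite, and that it is non-zero exactly when $\mu=0$.

Consider two segments of lengths $d$ and $d'$. If they have different colours and $d\equiv d'\pmod2$, they contribute $\min(d,d')$ central $L$-values to $\eta_\emptyset$. If they have one colour and $d\not\equiv d'$, they contribute $\min(d,d')$ central values to $D$. In all other cases they contribute nothing. Summing over pairs of strings in \eqref{eq:relevant}, and using
\[
\min(d,d')+\min(d-1,d'-1)-\min(d,d'-1)-\min(d-1,d')=1_{d=d'},
\]
we obtain $\mu=\sum_{d_{1,i}=d_{2,j}}\operatorname{ord}_{s=1/2}L(s,\sigma_{1,i}\times\sigma_{2,j})$. Theorem~\ref{thm:isobaric} now gives part 3. It also gives the existence and invariance of $\cP_H^*$, and its dependence on $T$. The final equivalence follows because $Z^\natural(\cdot,\nu)\neq0$, and because a non-zero invariant form on $\Pi$ makes every $\Pi_v$ distinguished.

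\subsubsection{Comparison with the known periods}

If $\psi$ is tempered, there are no arrows and no critical pairs. Then $\delta=0$, and $p_\varphi$ is the term $\m=\emptyset$, which is the Ichino--Yamana period by (B).

Suppose that $\cP_H$ converges absolutely on $\Pi$. By \eqref{eq:asymptotic}, $J^{tT}(\varphi)$ tends to $\cP_H(\varphi)$ for every $T\in\cC$. Hence $p_\varphi$ is the constant $\cP_H(\varphi)$. This gives $\cP_H^*=\cP_H$ if $\psi$ is tempered or not relevant.

The remaining case does not occur. Indeed, take a string with segments of lengths $d\geq2$ and $d-1$, built on a cuspidal representation of $\GL_r$. All midpoints have real part zero, so we may list these two segments first in $w_*$. Let $Q$ have one outer block, on the left, of size $(d-1)r$. By the proof of Proposition~\ref{prop:Eis}, for some $\varphi\in\Pi$ the constant term $\varphi_Q$ has a component with $\xi=0$ that is non-zero at the identity. As $\varphi-\varphi_Q$ decays rapidly along $\fz_Q^+$, the form $\varphi$ is not integrable on $[H]$.\qed

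\subsection{The second example}\label{subsec:check}

We verify \eqref{eq:example}. There are two strings, of ranks $1$ and $2$, which we order in this way. A surviving matching has one pair from each string, with exponents $\xi_1$ and $\xi_2$, and $\bar R_\m=1/\theta_\m$. Let $c$ be the difference of the coordinates $x$ of the two long segments. Inspecting $c_\m$, we find that $\eta_\m/D=c^\mu$ if the two pairs are on opposite sides. If they are on the same side, then $\eta_\m/D=(c+\xi_i)^\mu$, where $i$ is the inner pair.

Since \eqref{eq:V} does not depend on $z^0$, we may take $c=0$. Then $V$ is the value at $\xi=0$ of
\[
\sum_\pm\frac{\xi_2^{\mu-1}\,e^{\pm(\xi_1S_1^\pm+\xi_2(S_3^\pm-S_1^\pm))}-\xi_1^{\mu-1}\,e^{\pm(\xi_2S_2^\pm+\xi_1(S_3^\pm-S_2^\pm))}}{\xi_1-\xi_2}.
\]
For $\mu=1$, the summands tend to $\pm(S_1^\pm+S_2^\pm-S_3^\pm)=\pm(T_1^\pm-T_3^\pm)$. For $\mu=2$, each tends to $-1$.

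\begin{thebibliography}{CFKRS05}
\bibitem[AB84]{AB} M. Atiyah and R. Bott, \emph{The moment map and equivariant cohomology}, Topology 23 (1984).
\bibitem[Art81]{Art} J. Arthur, \emph{The trace formula in invariant form}, Ann. of Math. 114 (1981).
\bibitem[BZSV24]{BZSV} D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.
\bibitem[Boi25]{Boi} P. Boisseau, \emph{Residues of Rankin--Selberg Zeta integrals and the split non-tempered Gan--Gross--Prasad conjectures}, arXiv:2511.21798.
\bibitem[Boi26]{Boi2} P. Boisseau, \emph{The fine spectral expansion of the Rankin--Selberg period}, arXiv:2601.02542.
\bibitem[Cha22]{Chan} K. Y. Chan, \emph{Restriction for general linear groups: the local non-tempered Gan--Gross--Prasad conjecture (non-Archimedean case)}, J. Reine Angew. Math. 783 (2022).
\bibitem[CC25]{CC} C. Chen and R. Chen, \emph{Non-tempered Gan--Gross--Prasad conjecture for Archimedean general linear groups}, arXiv:2507.04355.
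\bibitem[CFKRS05]{CFKRS} J. B. Conrey, D. Farmer, J. Keating, M. Rubinstein and N. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. 91 (2005).
\bibitem[GGP20]{GGP} W. T. Gan, B. Gross and D. Prasad, \emph{Branching laws for classical groups: the non-tempered case}, Compos. Math. 156 (2020).
\bibitem[Gur22]{Gur} M. Gurevich, \emph{On restriction of unitarizable representations of general linear groups and the non-generic local Gan--Gross--Prasad conjecture}, J. Eur. Math. Soc. 24 (2022).
\bibitem[IY15]{IY} A. Ichino and S. Yamana, \emph{Periods of automorphic forms: the case of $\GL_{n+1}\times\GL_n$}, Compos. Math. 151 (2015).
\bibitem[Jac09]{Jac} H. Jacquet, \emph{Archimedean Rankin--Selberg integrals}, Contemp. Math. 489 (2009).
\bibitem[JLR99]{JLR} H. Jacquet, E. Lapid and J. Rogawski, \emph{Periods of automorphic forms}, J. Amer. Math. Soc. 12 (1999).
\bibitem[JPSS83]{JPSS} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).
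\bibitem[KS88]{KS} C. D. Keys and F. Shahidi, \emph{Artin $L$-functions and normalization of intertwining operators}, Ann. Sci. \'Ec. Norm. Sup\'er. 21 (1988).
\bibitem[MW89]{MW89} C. M\oe glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 22 (1989).
\bibitem[MW95]{MW95} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.
\bibitem[Zyd22]{Zyd} M. Zydor, \emph{Periods of automorphic forms over reductive subgroups}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\end{thebibliography}

\end{document}
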